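\documentclass[a4paper,10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newcommand{\K}{\mathbb{K}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\sdepth}{sdepth}

\numberwithin{equation}{section}

\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}
\newtheorem{defn}[equation]{Definition}
\newtheorem{defnalpha}{Definition}
\renewcommand{\thedefnalpha}{\Alph{defnalpha}}

\begin{document}

\title{Non-partitionable spheres and weighted posets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a simplicial $3$-sphere which is not partitionable, and a Cohen-Macaulay poset with $142$ elements whose order complex is not partitionable. The latter disproves a conjecture of A.~Garsia from 1980. Both examples are obtained by attaching weights to a small complex. They have the least possible dimension, since we also prove that every two-dimensional Cohen-Macaulay complex is partitionable. We deduce that depth can exceed Stanley depth by any amount, even for Gorenstein rings defined by edge ideals.
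\end{abstract}

\maketitle

\section*{Introduction}

Let $\Delta$ be a simplicial complex whose facets all have $d$ vertices, and let $F_1,\dotsc,F_m$ be a shelling of it. The faces of $F_j$ which lie in no earlier facet are those containing a certain face $R(F_j)$. Thus $\Delta$ is the disjoint union of the intervals $[R(F_j),F_j]$, and summing over one interval at a time we find that its $h$-polynomial is
\[
\sum_{\sigma\in\Delta}t^{|\sigma|}(1-t)^{d-|\sigma|}=\sum_{j=1}^m t^{|R(F_j)|}.
\]
The order of the facets plays no role in this calculation. What is used is the following property, which goes back to the theses of M.~Ball and J.~S.~Provan.

\begin{defnalpha}
A \emph{partitioning} of a pure simplicial complex $\Delta$ is a choice of a face $R(F)\subseteq F$ for every facet $F$, such that each face of $\Delta$ lies in exactly one of the intervals $[R(F),F]=\{\sigma : R(F)\subseteq\sigma\subseteq F\}$. If a partitioning exists we call $\Delta$ \emph{partitionable}.
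\end{defnalpha}

Our purpose is to decide whether spheres, Cohen-Macaulay posets and two-dimensional Cohen-Macaulay complexes always have this property.

In \cite{Stanley1979} R.~Stanley conjectured that every Cohen-Macaulay complex is partitionable, and in \cite[Remark 5.2]{Garsia1980} A.~Garsia made the conjecture for order complexes of posets. Stanley's conjecture was disproved in dimension three by A.~Duval, B.~Goeckner, C.~Klivans and J.~Martin \cite{DGKM2016}. A balanced counterexample was then found by M.~Juhnke-Kubitzke and L.~Venturello \cite{JV2019}. These examples left open Garsia's conjecture, the case of balls and spheres, and the case of dimension two, see \cite[Section 4]{DGKM2016} and \cite{DKM2017}. Non-shellable spheres have long been known \cite{Lickorish1991}. On the other hand, a sphere is partitionable if it comes from a complete simplicial fan \cite{KS1991} or from an oriented matroid polytope \cite{KO1996}.

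As far as we know the three questions have remained open, and we settle them here. Every closed PL manifold of dimension at least three, and in particular every sphere of such a dimension, has a flag triangulation which is not partitionable. The same is true for balls (Theorem \ref{spherethm}). Garsia's conjecture fails in dimension three (Theorem \ref{posetthm}). In dimension two Stanley's conjecture is true (Theorem \ref{dimtwo}).

Our weighted posets resemble a construction of H.~Strohmayer \cite{Strohmayer2008}. To study operads of compatible structures he attached weights to a well understood poset, by taking its fiber product with the poset of weighted partitions. The weights destroy total semimodularity, but he showed by a recursive atom ordering that the Cohen-Macaulay property survives. We choose weights which destroy partitionability as well. Their effect is to multiply the facets faster than certain faces of codimension two, so that a counting argument applies. For posets we use the fiber product of two independent weightings, and for spheres we take the weights in a finite group.

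Gluing many copies of one complex and applying the pigeonhole principle is the method of \cite{DGKM2016}. There all copies share one subcomplex of codimension one, so the result is not a manifold. The weights let us prescribe which copies share which faces.

Section \ref{section1} contains the general facts about partitionings, including the theorem in dimension two. In Section \ref{section2} we introduce weighted posets and their fiber products and disprove Garsia's conjecture. In Section \ref{section3} we construct the spheres, and we conclude with the consequences for Stanley depth.

Complexes and posets are finite, and the empty set counts as a face. We fix an arbitrary field $\K$ and write $[N]=\{1,\dotsc,N\}$. The order complex of a poset $P$, whose faces are the chains of $P$, is written $\Delta(P)$. The join of complexes is written $*$, and PL stands for piecewise linear.

\section{Partitionings of simplicial complexes}
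\label{section1}

\subsection{Simplicial complexes}

We first collect the notions which will be needed. A general reference is \cite{Bjorner1995}.

\begin{defn}
A complex $\Delta$ is \emph{Cohen-Macaulay} over $\K$ if $\widetilde H_i(\lk\sigma;\K)=0$ for all $\sigma\in\Delta$ and all $i<\dim\lk\sigma$. A pure complex of dimension $d$ is \emph{constructible} if it is a simplex, or if it is the union of two constructible complexes of dimension $d$ whose intersection is constructible of dimension $d-1$. A complex is \emph{flag} if every set of pairwise adjacent vertices is a face.
\end{defn}

Over every field one has, by \cite[Section 11]{Bjorner1995},
\begin{equation}
\label{implications}
\text{shellable}\implies\text{constructible}\implies\text{Cohen-Macaulay}.
\end{equation}
A poset is called Cohen-Macaulay if its order complex is.

\begin{defn}
Given a partitioning, we say that a facet $F$ \emph{owns} the faces in $[R(F),F]$. Thus every face has exactly one owner.
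\end{defn}

\begin{prop}
\label{ownership}
Let $\Delta$ be a complex with a partitioning.
\begin{enumerate}
\item If $\sigma$ and $\tau$ are faces of a facet $F$, then $F$ owns $\sigma\cap\tau$ iff it owns both $\sigma$ and $\tau$.
\item The link of every face of $\Delta$ is partitionable.
\end{enumerate}
\end{prop}
\begin{proof}
Both conditions in (1) say that $R(F)\subseteq\sigma\cap\tau$. The link of $\sigma$ is the disjoint union of the intervals $[R(F)\setminus\sigma,F\setminus\sigma]$, where $F$ runs over the facets containing $\sigma$.
\end{proof}

\subsection{Complexes of dimension two}

\begin{thm}
\label{dimtwo}
Every two-dimensional complex which is Cohen-Macaulay over $\K$ is partitionable.
\end{thm}
\begin{proof}
Let $\Delta$ be such a complex. It is pure and connected, its vertex links are connected, and $H_1(\Delta;\K)=0$. In particular its graph has no cut vertex.

Choose a set $T$ of triangles whose boundaries form a basis of the cycle space $Z_1(\Delta;\K)$, and choose $t_0\in T$. We begin with the interval $[\emptyset,t_0]$ and the intervals $[t,t]$ for the triangles $t\notin T$. Further intervals will be added one at a time.

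At any stage let $U$ be the set of faces not yet covered, and let $U_0$, $U_1$ and $U_2$ be the sets of its vertices, edges and triangles. Let $Z(U)$ be the space of $1$-chains $c$ supported on $U_1$ such that $\partial c$ has coefficient zero at each vertex of $U_0$. We will maintain two conditions.
\begin{enumerate}
\item[(a)] Every edge with an endpoint in $U_0$ belongs to $U_1$.
\item[(b)] The space $Z(U)$ has a basis $(b_t)_{t\in U_2}$ in which $b_t$ is supported on the edges of $t$.
\end{enumerate}
At the start (a) is clear. Forgetting the coefficients of the edges of $t_0$ defines a surjection $Z_1(\Delta;\K)\to Z(U)$ with kernel $\K\,\partial t_0$, and this gives (b).

Suppose that $U_0\neq\emptyset$. Consider a triangle $t=\{p,v,q\}\in U_2$ such that $v$ is its only vertex in $U_0$, and put $h_t=[p,v]+[v,q]$. By (a) we have $h_t\in Z(U)$. The chain $b_t$ is a linear combination of $h_t$ and $[p,q]$. The latter can occur only if $\{p,q\}\in U_1$, and then it too lies in $Z(U)$. Hence we can replace $b_t$ by $h_t$ or by $[p,q]$ and still have a basis. We do this for all such triangles, one after the other.

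We claim that now $b_t=h_t$ for at least one of them. Take a connected component of the graph induced on $U_0$. It has at least two neighbors outside $U_0$, since the graph of $\Delta$ is connected, has no cut vertex, and has at least three vertices outside $U_0$. So there is a path between distinct vertices $w,w'\notin U_0$ which has interior vertices, all of them in $U_0$. By (a) this path is an element of $Z(U)$. The linear form
\[
\varphi(c)=\sum_{v\in U_0}\bigl(\text{coefficient of $[w,v]$ in $c$}\bigr)
\]
takes the value $1$ on it. Thus $\varphi(b_t)\neq0$ for some $t\in U_2$. This is impossible if $t$ has no vertex in $U_0$, and also if $b_t=[p,q]$ as above. If $t$ has at least two vertices in $U_0$, then $b_t$ is a multiple of $\partial t$ and $\varphi(\partial t)=0$. The only possibility left is $b_t=h_t$, which proves the claim.

For this $t=\{p,v,q\}$ we add the interval $[\{v\},t]$. It consists of $\{v\}$, $\{p,v\}$, $\{v,q\}$ and $t$, all of which are in $U$. Let $U'$ be the rest of $U$. Condition (a) holds for $U'$ because none of $p,v,q$ is in $U'_0$. Forgetting the coefficients of $[p,v]$ and $[v,q]$ defines a map $Z(U)\to Z(U')$. It is surjective, since the coefficient of $v$ in a boundary can be corrected with a multiple of $[p,v]$, and its kernel is $\K h_t=\K b_t$. The images of the other basis elements therefore satisfy (b) for $U'$.

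After finitely many steps $U_0=\emptyset$. Then $Z(U)$ is the space of all chains on $U_1$, and by (b) the coefficients of the $b_t$ form an invertible matrix. A non-zero term of its determinant is a bijection $t\mapsto e_t$ from $U_2$ to $U_1$ with $e_t\subset t$. The intervals $[e_t,t]$ complete the partitioning.
\end{proof}

\begin{rem}
Cohen-Macaulay complexes of dimension at most one are shellable. Hence three is the least dimension of any counterexample to Stanley's conjecture.
\end{rem}

\subsection{Joins and Stanley depth}

Let $\K[\Delta]$ be the Stanley-Reisner ring of $\Delta$. By \cite{HVZ2009} its \emph{Stanley depth} $\sdepth\K[\Delta]$ is the largest $s$ such that $\Delta$ is a disjoint union of intervals $[\rho,\tau]$ with $|\tau|\geq s$.

The counterexample of \cite{DGKM2016} also disproved the conjecture $\sdepth\geq\depth$ of \cite{Stanley1982}. There the difference is one. L.~Katth\"an \cite{Katthan2016} proposed a conjecture which implies that $\sdepth\geq\depth-1$ for every quotient of a polynomial ring by a monomial ideal. The following averaging argument shows that the defect in fact grows under joins.

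\begin{prop}
\label{joins}
Let $\Delta$ be a pure complex with $f$ faces, whose facets have $d$ vertices. If $\Delta$ is not partitionable, then the join $\Delta^{*n}$ of $n$ copies of $\Delta$ satisfies
\[
\sdepth\K[\Delta^{*n}]\leq dn-n/f.
\]
\end{prop}
\begin{proof}
The faces of $\Delta^{*n}$ are the $n$-tuples of faces of $\Delta$, and its intervals are the products $\prod_i[\rho_i,\tau_i]$. Call such an interval \emph{short at $i$} if $\tau_i$ is not a facet of $\Delta$.

Consider any decomposition of $\Delta^{*n}$ into disjoint intervals. Fixing all entries of the tuple except the $i$th, we obtain a decomposition of $\Delta$ into intervals $[\rho_i,\tau_i]$. It is not a partitioning, so one of these $\tau_i$ is not a facet. Hence at least $f^{n-1}$ of the $f^n$ tuples lie in intervals which are short at $i$. Summing over $i$, we find a tuple whose interval is short at $n/f$ or more indices. The top of that interval has at most $dn-n/f$ vertices.
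\end{proof}

\section{Weighted posets}
\label{section2}

\subsection{Fiber product of weighted posets}

A subset $A$ of a poset $X$ is \emph{convex} if $x\leq y\leq z$ and $x,z\in A$ imply $y\in A$.

\begin{defn}
Let $A\subseteq X$ be convex and let $N\geq1$. The \emph{weighted poset} $X(A,N)$ consists of the elements of $X\setminus A$ and the pairs $(x,i)\in A\times[N]$. We call $i$ the \emph{weight} of $(x,i)$. One element is less than or equal to another if this holds for the underlying elements of $X$ and if, whenever both have weights, the weights agree.
\end{defn}

Convexity is what makes this relation transitive. Forgetting the weights is a poset map to $X$, so we can form fiber products over $X$ in the sense of \cite{BW2005,Strohmayer2008}.

\begin{defn}
For two convex subsets $A,B\subseteq X$ we put
\[
X_N:=X(A,N)\times_X X(B,N).
\]
\end{defn}

Thus an element of $X_N$ is an element of $X$ which has a \emph{first weight} if it lies in $A$ and a \emph{second weight} if it lies in $B$. The order is that of $X$, with the requirement that weights of the same kind agree.

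\begin{prop}
\label{fiberconstructible}
Suppose that the order complexes of $X$, $X\setminus A$, $X\setminus B$ and $X\setminus(A\cup B)$ are constructible of dimensions $d$, $d-1$, $d-1$ and $d-2$ respectively. Then $\Delta(X_N)$ is constructible of dimension $d$ for every $N$.
\end{prop}
\begin{proof}
Let $\Delta_{ij}$ consist of the chains of $X_N$ in which every first weight is $i$ and every second weight is $j$. Then $\Delta_{ij}\cong\Delta(X)$, and $\Delta(X_N)$ is the union of these complexes.

Fix $i$. For $j>1$ the intersection of $\Delta_{ij}$ with $\bigcup_{j'<j}\Delta_{ij'}$ consists of the chains in $\Delta_{ij}$ without second weights. It is isomorphic to $\Delta(X\setminus B)$. Hence $\Delta_i:=\bigcup_j\Delta_{ij}$ is constructible of dimension $d$.

For $i>1$ the intersection of $\Delta_i$ with $\bigcup_{i'<i}\Delta_{i'}$ consists of all chains without first weights. It is the union of $N$ copies of $\Delta(X\setminus A)$ along one common copy of $\Delta(X\setminus(A\cup B))$, and is therefore constructible of dimension $d-1$. So $\bigcup_i\Delta_i$ is constructible.
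\end{proof}

\subsection{A poset with fourteen elements}

\begin{defn}
\label{theposet}
From now on $X$ is the poset with the four levels
\[
\{x_0,x_1,x_2\},\quad\{y_0,y_1,y_2,y_3\},\quad\{z_0,z_1,z_2,z_3\},\quad\{w_0,w_1,w_2\}
\]
and the covering relations
\[
\begin{array}{r@{\qquad\qquad}l@{\qquad\qquad}l}
x_1\prec y_0, & y_0\prec z_1,z_2,z_3, & z_0\prec w_1,\\
x_0,x_1\prec y_1, & y_1\prec z_0,z_1, & z_1\prec w_0,w_1,\\
x_1,x_2\prec y_2, & y_2\prec z_0,z_2,z_3, & z_2\prec w_1,w_2,\\
x_2,x_0\prec y_3, & y_3\prec z_0,z_2, & z_3\prec w_2,w_0.
\end{array}
\]
The weighted subsets are
\[
A=\{x_1,x_2,y_0,y_1,y_2,y_3,z_0,z_3\},\qquad
B=\{w_1,w_2,z_0,z_1,z_2,z_3,y_0,y_3\}.
\]
\end{defn}

The involution $x_k\leftrightarrow w_k$, $y_k\leftrightarrow z_k$ reverses the order and exchanges $A$ and $B$. We refer to it as duality. The set $A$ is convex, since it avoids the fourth level and contains the whole second level. By duality $B$ is convex too.

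To show that $\Delta(X)$ is shellable we use the following notion of A.~Bj\"orner and M.~Wachs \cite{BW1983}.

\begin{defn}
\label{rao}
A bounded graded poset of length one has a \emph{recursive atom ordering} by convention. For greater length, an ordering $a_1,\dotsc,a_m$ of the atoms is \emph{recursive} if the following holds for each $j$.
\begin{enumerate}
\item The interval $[a_j,\hat1]$ has a recursive atom ordering which begins with those of its atoms that cover one of $a_1,\dotsc,a_{j-1}$.
\item Each element which lies above $a_j$ and above one of $a_1,\dotsc,a_{j-1}$ is greater than or equal to an element covering $a_j$ and one of $a_1,\dotsc,a_{j-1}$.
\end{enumerate}
\end{defn}

If $P\cup\{\hat0,\hat1\}$ has a recursive atom ordering, then $\Delta(P)$ is shellable \cite[Theorem 3.2 and Proposition 2.3]{BW1983}. In length two every ordering is recursive. In length three an ordering is recursive provided that each atom after the first has an upper cover in common with an earlier one.

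\begin{prop}
\label{baseshellable}
The complex $\Delta(X)$ is shellable of dimension three.
\end{prop}
\begin{proof}
Order the atoms of $X\cup\{\hat0,\hat1\}$ as $x_1,x_2,x_0$. In the table below, the row of $x$ orders the atoms $y$ of $[x,\hat1]$, and the parenthesis after $y$ orders the atoms of $[y,\hat1]$. We underline the elements which \ref{rao}(1) requires to come first.
\[
\begin{array}{llll}
x_1: & y_0\ (z_1,z_2,z_3), & y_2\ (\underline{z_2},\underline{z_3},z_0), & y_1\ (\underline{z_1},\underline{z_0})\\[2pt]
x_2: & \underline{y_2}\ (z_2,z_3,z_0), & y_3\ (\underline{z_2},\underline{z_0}) & \\[2pt]
x_0: & \underline{y_1}\ (z_1,z_0), & \underline{y_3}\ (\underline{z_0},z_2). &
\end{array}
\]
Any two of the $z_k$, except for $z_0$ and $z_3$, have a common upper cover. So the orderings in parentheses are recursive.

It remains to check \ref{rao}(2) for the ordering of the $x_k$ and for the three rows. There is nothing to check for a first atom, or for an atom all of whose upper covers are underlined. This leaves three cases.
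\begin{enumerate}
\item $x_2$ after $x_1$. Every element above $x_2$ other than $y_3$ is greater than or equal to $y_2$, and $y_3$ is not above $x_1$.
\item $y_2$ after $y_0$. Every element above $y_2$ other than $z_0$ is greater than or equal to $z_2$ or $z_3$, and $z_0$ is not above $y_0$.
\item $y_3$ after $y_1$. The common upper bounds are $z_0$, $w_1$ and $\hat1$, and they are all greater than or equal to $z_0$. \qedhere
\end{enumerate}
\end{proof}

\subsection{Garsia's conjecture}

\begin{thm}
\label{posetthm}
For $N\geq5$ the three-dimensional complex $\Delta(X_N)$ is constructible but not partitionable. In particular $X_5$ is a poset with $142$ elements which is Cohen-Macaulay over every field and whose order complex is not partitionable.
\end{thm}
\begin{proof}
The order complex of $X\setminus B$ is the cone with apex $w_0$ over the path $x_0,y_1,x_1,y_2,x_2$. It is shellable of dimension two, and by duality so is that of $X\setminus A$. The order complex of $X\setminus(A\cup B)$ is the edge $\{x_0,w_0\}$. By Propositions \ref{fiberconstructible} and \ref{baseshellable} and by \eqref{implications}, the complex $\Delta(X_N)$ is constructible and Cohen-Macaulay. The number of elements of $X_N$ is $2+8N+4N^2$.

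Suppose that $\Delta(X_N)$ has a partitioning. Fix $(i,j)\in[N]^2$, and let each element of $X$ stand for its copy with first weight $i$ and second weight $j$, as far as it has weights. For $k=1,2$ consider the facets
\[
F_k=\{x_1,y_k,z_k,w_1\},\qquad F_k^-=\{x_1,y_0,z_k,w_1\},\qquad F_k^+=\{x_1,y_k,z_0,w_1\}.
\]
Call the pair $(i,j)$ \emph{exceptional} if, for some $k$, the facet $F_k^-$ owns $\{z_k,w_1\}$ or the facet $F_k^+$ owns $\{x_1,y_k\}$.

The edge $\{z_k,w_1\}$ depends only on $k$ and $j$, and the edge $\{x_1,y_k\}$ only on $k$ and $i$. So there are $4N$ such edges, each with one owner. Since each of the facets $F_k^\pm$ determines $(i,j)$, at most $4N$ pairs are exceptional. As $N^2>4N$, we may assume that $(i,j)$ is not exceptional.

The only element of $X_N$ below $y_0$ is $x_1$. Hence $F_k^-$ is the only facet containing $\{y_0,z_k,w_1\}$, and it owns this triangle. It does not own $\{z_k,w_1\}$, so by Proposition \ref{ownership} it does not own $\{x_1,z_k,w_1\}$.

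The only elements of $X_N$ strictly between $x_1$ and $z_k$ are $y_0$ and $y_k$. Indeed this is so in $X$, and the weights are forced because $x_1\in A$ and $z_k\in B$. Thus the triangle $\{x_1,z_k,w_1\}$ lies only in $F_k^-$ and $F_k$, and its owner must be $F_k$.

The dual argument shows that $F_k$ owns $\{x_1,y_k,w_1\}$. By Proposition \ref{ownership} it then owns the edge $\{x_1,w_1\}$. This holds both for $F_1$ and for $F_2$, which is a contradiction.
\end{proof}

\section{Non-partitionable spheres}
\label{section3}

The proof above starts from triangles which lie in only one facet, and the weights make other triangles lie in many facets. Neither can happen in a sphere. We therefore change both the small complex and the weights, so that different copies share nothing but edges and vertices.

\subsection{A weighted pair of pants}

The boundary of the icosahedron is a flag complex with vertices $p$, $q$, $u_i$, $l_i$, where $i\in\mathbb{Z}/5$, and with triangles
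\[
\{p,u_i,u_{i+1}\},\quad\{u_i,u_{i+1},l_{i+1}\},\quad\{u_i,l_i,l_{i+1}\},\quad\{q,l_i,l_{i+1}\}.
\]

\begin{defn}
Let $D$ be obtained from this complex by deleting the edges $\{p,u_1\}$, $\{q,l_1\}$ and $\{u_3,l_4\}$ together with the six triangles containing them. Let $V$ be its set of vertices.
\end{defn}

The complex $D$ is a sphere with three quadrilateral holes, whose vertex sets are
\[
\{p,u_0,u_1,u_2\},\quad\{q,l_0,l_1,l_2\},\quad\{u_3,u_4,l_3,l_4\}.
\]
We will use that $D$ is flag, that every vertex lies on a hole, and that $D$ has more triangles than vertices, namely $14$ against $12$.

The weights will be the elements of a finite group. Let $\Omega$ be the set of words of length at most six in the alphabet $V$ in which adjacent letters are distinct. Let $\alpha\in V$ act on $\Omega$ by exchanging $\omega$ and $\alpha\omega$ whenever both belong to $\Omega$, and by fixing the other words. Let $W$ be the group generated by these twelve involutions.

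A non-empty word $\omega\in\Omega$, read as an element of $W$, sends the empty word to $\omega$ and so is not the identity. Hence the Cayley graph $G$, with vertex set $W$ and edges $\{g,g\alpha\}$, is regular of degree $12$ and has no cycle of length at most six. It is connected and has $6|W|$ edges.

\begin{defn}
To a triangle $\{\alpha,\beta,\gamma\}$ of $D$ and a \emph{weight} $g\in W$ we associate the tetrahedron $\{g,g\alpha,g\beta,g\gamma\}$. Let $\Gamma$ be the complex on $W$ generated by all these tetrahedra.
\end{defn}

The tetrahedra of weight $g$ form the cone $C_g$ with apex $g$ over a copy $gD$ of $D$. Since $G$ has no cycles of length three or four, two different cones $C_g$ and $C_h$ meet in the edge $\{g,h\}$ if $g$ and $h$ are adjacent in $G$, in one vertex if they are at distance two, and not at all otherwise. In particular $\Gamma$ has $14|W|$ tetrahedra.

In the next proof we view a partitioning as an orientation of the dual graph with one sink for each face, as G.~Kalai did for shellings of polytopes in \cite{Kalai1988}.

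\begin{prop}
\label{obstruction}
Let $\Delta$ be a pure three-dimensional complex in which the link of every edge is a cycle or a path. If $\Delta$ contains $\Gamma$ as a subcomplex, then $\Delta$ is not partitionable.
\end{prop}
\begin{proof}
Suppose that $\Delta$ has a partitioning. An edge $e$ of a tetrahedron $F$ lies in two triangles of $F$. Call the pair $(F,e)$ a \emph{sink} if $F$ owns both of them and a \emph{source} if it owns neither.

Fix $e$. By Proposition \ref{ownership} the pair $(F,e)$ is a sink iff $F$ owns $e$, so there is exactly one sink at $e$. Let $m$ be the number of tetrahedra containing $e$ and let $s$ be the number of sources at $e$. Counting the triangles containing $e$ by their owners, we find that there are $m+1-s$ of them. Their number is $m$ if the link of $e$ is a cycle and $m+1$ if it is a path. Thus $s\leq1$. Altogether there are at most $12|W|$ sinks and sources at the edges of $G$.

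Now let $F=\{g,g\alpha,g\beta,g\gamma\}$ be a tetrahedron of $\Gamma$ of weight $g$. Among the three triangles of $F$ containing $g$ there are two such that $F$ owns both or neither. They meet in one of $\{g,g\alpha\}$, $\{g,g\beta\}$ and $\{g,g\gamma\}$, which are edges of $G$. So each tetrahedron of $\Gamma$ gives a sink or a source at an edge of $G$, and we arrive at the contradiction $14|W|\leq12|W|$.
\end{proof}

\begin{rem}
The same count shows that $\Gamma$ has no linear embedding in $\mathbb{R}^3$. The dihedral angles at the three edges through a vertex of a tetrahedron add up to more than $\pi$, while those around an edge add up to at most $2\pi$. This is consistent with the positive results for geometrically realized spheres mentioned in the introduction.
\end{rem}

\subsection{Embedding in a sphere}

There is no such obstruction to a PL embedding.

\begin{prop}
\label{embedding}
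The complex $\Gamma$ has a PL embedding in the three-dimensional ball.
\end{prop}
\begin{proof}
We first embed $\Gamma$ in a closed orientable $3$-manifold. For each $\alpha\in V$ draw a small triangle $\{\alpha,\alpha',\alpha''\}$ in the hole at $\alpha$, so that it meets $D$ only in $\alpha$ and the twelve triangles are disjoint. Extend $D$ and these triangles to a triangulation $S$ of the $2$-sphere. Let $v$ be one of the two apexes of the suspension of $S$. Let $\Sigma$ be this suspension with the interiors of the twelve tetrahedra $\tau_\alpha=\{v,\alpha,\alpha',\alpha''\}$ removed.

Take one copy $\Sigma_g$ of $\Sigma$ for each $g\in W$. For each edge $\{g,g\alpha\}$ of $G$, glue the boundary of $\tau_\alpha$ in $\Sigma_g$ to the boundary of $\tau_\alpha$ in $\Sigma_{g\alpha}$ by the simplicial map which exchanges $v$ and $\alpha$ and fixes $\alpha'$ and $\alpha''$. The resulting space $M$ consists of tetrahedra with their triangles glued in pairs.

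The vertex $v$ of $\Sigma_g$ is identified precisely with the vertices $\alpha$ of $\Sigma_{g\alpha}$, for $\alpha\in V$. Call this point $g$. Its link is obtained from $S$ by removing twelve disjoint triangles and filling each hole with the link of a vertex $\alpha$ in $\Sigma$, which is a disk. The link of a vertex $\alpha'$ or $\alpha''$ becomes the union of two disks along their boundaries, and the other vertex links are unchanged. So all vertex links are $2$-spheres. Moreover no edge has its two endpoints identified. Hence $M$ is a closed PL $3$-manifold. If we give all the $\Sigma_g$ the same orientation, then every gluing map reverses the boundary orientation, being a transposition. Thus $M$ is orientable.

The cone $v*D$ in $\Sigma$ meets $\tau_\alpha$ only in the edge $\{v,\alpha\}$. Its copies in $M$ are therefore glued to each other exactly as the cones $C_g$ are, and their union is a copy of $\Gamma$.

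The edges and triangles of $gD$ belong to no cone other than $C_g$. We can thus collapse $\Gamma$ onto $G$ by removing the pairs $(\sigma,\sigma\cup\{g\})$, first for the triangles and then for the edges $\sigma$ of each $gD$. It follows that a regular neighborhood of $\Gamma$ in $M$ is also a regular neighborhood of $G$, see \cite[Chapter 3]{RS1972}. A regular neighborhood of a connected graph in an orientable $3$-manifold is an orientable handlebody, and this has a PL embedding in a ball.
\end{proof}

\begin{prop}
\label{gammaflag}
The complex $\Gamma$ is flag.
\end{prop}
\begin{proof}
Let $\sigma$ be a set of at least three vertices which are pairwise adjacent in $\Gamma$. Their distances in $G$ are at most two. As $G$ has no triangles, some $a,b\in\sigma$ are at distance two. Let $g$ be their common neighbor. For any further $c\in\sigma$, the shortest paths in $G$ between $a$, $b$ and $c$ have at most six edges in all, so their union is a tree. In this tree $c$ is within distance two of both $a$ and $b$, whence $c=g$ or $c$ is a neighbor of $g$.

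Thus $\sigma\setminus\{g\}$ consists of vertices of $gD$. The edges of $\Gamma$ between them belong to $gD$, since no other cone contains two neighbors of $g$. As $D$ is flag, $\sigma$ is a face of $C_g$.
\end{proof}

To pass from an embedding to a triangulation in which $\Gamma$ is not subdivided, we use a theorem of K.~Adiprasito and Z.~Pat\'akov\'a.

\begin{thm}[\cite{AP2025}]
\label{extension}
If a finite simplicial complex has a PL embedding in a closed PL manifold, then some triangulation of the manifold contains it as a subcomplex.
\end{thm}

\subsection{Proof of non-partitionability}

\begin{thm}
\label{spherethm}
Let $d\geq3$. Every closed PL manifold of dimension $d$, and in particular the $d$-sphere, has a flag triangulation which is not partitionable. So has the $d$-ball.
\end{thm}
\begin{proof}
Let $\rho$ be a simplex with $d-3$ vertices, so that $\rho=\emptyset$ if $d=3$, and put $\Gamma'=\Gamma*\rho$. By Proposition \ref{gammaflag} the complex $\Gamma'$ is flag. By Proposition \ref{embedding} it has a PL embedding in the join of a $3$-ball with $\rho$. This is a $d$-ball, and so it embeds in the given manifold. Theorem \ref{extension} provides a triangulation of the manifold which contains $\Gamma'$.

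Perform stellar subdivisions at all faces outside $\Gamma'$, in order of decreasing dimension, and let $\Delta$ be the result. Write $\hat\tau$ for the new vertex in $\tau$. The faces of $\Delta$ are the sets
\[
\sigma\cup\{\hat\tau_1,\dotsc,\hat\tau_r\},\qquad
\sigma\subset\tau_1\subset\dotsb\subset\tau_r,\quad\sigma\in\Gamma',\quad\tau_i\notin\Gamma',\quad r\geq0.
\]
Since $\Gamma'$ is flag, these conditions can be tested on pairs of vertices. So $\Delta$ is flag, and it still contains $\Gamma'$.

The link of $\rho$ in $\Delta$ is a pure three-dimensional complex containing $\Gamma$. The links of its edges are links of faces of codimension two in a closed manifold, and hence cycles. By Proposition \ref{obstruction} it is not partitionable, and by Proposition \ref{ownership} neither is $\Delta$.

Finally, take the $3$-sphere just constructed and delete a vertex not in $\Gamma$, together with all faces containing it. What remains is a flag $3$-ball containing $\Gamma$, to which Proposition \ref{obstruction} applies. Its join with $\rho$ is a flag $d$-ball, which is not partitionable by Proposition \ref{ownership}.
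\end{proof}

\begin{rem}
We do not know whether Theorems \ref{posetthm} and \ref{spherethm} can be combined, i.e.~whether there is a non-partitionable sphere which is the order complex of a poset.
\end{rem}

Recall that an \emph{edge ideal} is an ideal generated by squarefree quadratic monomials, or equivalently the Stanley-Reisner ideal of a flag complex.

\begin{cor}
For every $m$ there is an edge ideal $I$ in a polynomial ring $Q$ over $\K$ such that $Q/I$ is Gorenstein and
\[
\sdepth Q/I\leq\depth Q/I-m.
\]
There is also a Cohen-Macaulay poset whose Stanley-Reisner ring satisfies this inequality. In particular Katth\"an's conjecture is false.
\end{cor}
\begin{proof}
Let $\Delta$ be the flag $3$-sphere of Theorem \ref{spherethm}. Then $\Delta^{*n}$ is a flag sphere, so $\K[\Delta^{*n}]$ is a Gorenstein ring of depth $4n$ defined by an edge ideal. If instead $\Delta=\Delta(X_5)$, then $\Delta^{*n}$ is the order complex of the ordinal sum of $n$ copies of $X_5$, and $\K[\Delta^{*n}]=\K[\Delta]^{\otimes n}$ is Cohen-Macaulay of depth $4n$. In both cases we apply Proposition \ref{joins} with $n=mf$.
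\end{proof}

\end{document}
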